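# Higher signatures of stratified spaces beyond the fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Albin, Leichtnam, Mazzeo and Piazza proved that the image of the L-class of a Witt space in the homology of its fundamental group is a stratified homotopy invariant, provided an assembly map is rationally injective. We extend this theorem from the fundamental group to the exit-path category, and from Witt spaces to arbitrary self-dual constructible complexes. The corresponding assembly map is rationally injective when the fundamental groups of the strata satisfy the Farrell–Jones conjecture. We deduce, with no hypothesis on any group, that the *entire* L-class is a stratified homotopy invariant of a complete toric variety, and of any compact complex algebraic variety of pure dimension with a sufficiently fine algebraic Whitney stratification.

## 1. Introduction

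### 1.1 Known results

Let $f:X\to Y$ be an orientation-preserving stratified homotopy equivalence of compact Witt spaces, and let $r:Y\to B\Gamma$ classify the universal cover. Write $\mathcal L$ for the Goresky–MacPherson L-class. The main topological theorem of [ALMP1] says that, for smoothly stratified spaces,
$$r_*f_*\mathcal L(X)=r_*\mathcal L(Y)\in H_*(B\Gamma;\mathbb Q)\tag{1}$$
if $K_*(B\Gamma)\to K_*(C^*_r\Gamma)$ is rationally injective.

Friedman and McClure [FM] constructed a stratified homotopy invariant symmetric signature for Witt spaces. Banagl, Laures and McClure [BLM] constructed an integral L-homology fundamental class for PL IP-spaces and proved (1) for them under the L-theoretic Novikov hypothesis. The authors of [ALMP1] extended (1) to Cheeger spaces [ALMP2].

All these theorems concern the fundamental group of $Y$. When $Y$ is simply connected, (1) says only that the signatures agree. For isolated singularities more follows from the relative Novikov conjecture for manifolds with boundary, which Tian, Xie and Yu [TXY] proved for coarsely embeddable groups. We treat singularities of arbitrary dimension and depth.

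### 1.2 Setting

A *stratified polyhedron* is a compact polyhedron $X$ with a filtration by subpolyhedra $X_0\subset\dots\subset X_n=X$ that is a topological stratification in the sense of [GM]. Put $S_i=X_i-X_{i-1}$. Its components are the $i$-dimensional strata. Compact Whitney and Thom–Mather stratified spaces, including those of [ALMP1], are examples [Go].

A continuous map is *stratified* if it sends $S_i$ into $S_i$ for each $i$. Stratified homotopies are homotopies through such maps. This defines stratified homotopy equivalence.

We fix a triangulation $K$ in which each $X_i$ is a full subcomplex. We regard any simplicial complex as a category, with an arrow $\sigma\to\tau$ when $\tau$ is a face of $\sigma$. Thus $BK\simeq X$. The *fundamental category* $\Pi(X)$ is the ordinary category obtained from $K$ by inverting every arrow whose two open simplices lie in the same stratum. It is the usual combinatorial model of the opposite of MacPherson's exit-path category. A functor $r:\Pi(X)\to\mathcal D$ induces a map $r:X\to B\mathcal D$.

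Let $k=\mathbb Q$ or $\mathbb R$. A bounded complex of sheaves of $k$-vector spaces is *constructible* if its cohomology sheaves are locally constant of finite rank on each stratum. A *self-dual complex of degree $m$* is a constructible complex $F$ with a flip-invariant functional
$$\lambda\in H^m(X;F\otimes F)^*=\operatorname{Hom}(F,\mathbb DF[-m])$$
that corresponds to an isomorphism. Here $\mathbb D$ is Verdier duality. The intersection complex $IC_X$ of an oriented Witt space is an example, and so are the sheaves with which Banagl [Ba] defines L-classes of non-Witt spaces.

A self-dual complex has a class $[F]\in H_m(X;\mathbf L(k))$, whose rationalization is its Cappell–Shaneson L-class $\mathcal L(F)$; see §4. For Witt spaces $\mathcal L(IC_X)=\mathcal L(X)$.

Let $f:X\to Y$ be a stratified homotopy equivalence and $G$ a self-dual complex on $Y$. Then $f^*G$ is self-dual (Lemma 4.2), and we put
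$$\delta(f,G)=f_*[f^*G]-[G]\in H_m(Y;\mathbf L(k)).$$
If $X$ and $Y$ are oriented Witt spaces and $f_*[X]=[Y]$, then by Lemma 4.3 the rationalization of $\delta(f,IC_Y)$ is $f_*\mathcal L(X)-\mathcal L(Y)$.

For a groupoid $\mathcal H$, let $\mathbf L(k\mathcal H)$ be its projective L-spectrum. Symmetric and quadratic L-theory agree because $1/2\in k$. A diagram of groupoids $j\mapsto\mathcal G_j$ has an *assembly map*
$$\alpha_{\mathcal G}:\ (\operatorname{hocolim}_jB\mathcal G_j)_+\wedge\mathbf L(k)\longrightarrow\operatorname{hocolim}_j\mathbf L(k\mathcal G_j),$$
the homotopy colimit of the classical assembly maps.

For a small category $\mathcal D$, let $\mathcal D_q$ be the groupoid of chains $d_0\to\dots\to d_q$ and their isomorphisms. These form a simplicial groupoid with $\operatorname{hocolim}_q B\mathcal D_q\simeq B\mathcal D$ (§7). We obtain
$$\alpha_{\mathcal D}:\ B\mathcal D_+\wedge\mathbf L(k)\longrightarrow\operatorname{hocolim}_q\mathbf L(k\mathcal D_q).$$
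If $\mathcal D$ is a group, the diagram is constant up to equivalence and $\alpha_{\mathcal D}$ is the classical assembly map.

### 1.3 New results

**Theorem A.** *Let $f:X\to Y$ be a stratified homotopy equivalence of stratified polyhedra, $G$ a self-dual complex on $Y$, and $r:\Pi(Y)\to\mathcal D$ a functor to any small category. Then $\alpha_{\mathcal D}(r_*\delta(f,G))=0$. Hence, if $\alpha_{\mathcal D}$ is rationally injective,*
$$r_*f_*\mathcal L(f^*G)=r_*\mathcal L(G)\in H_*(B\mathcal D;\mathbb Q).$$

Taking $\mathcal D=\Gamma$ and $G=IC_Y$ gives (1), because rational injectivity of the $C^*$-algebraic assembly map implies that of $\alpha_\Gamma$ [LN].

Call a group *FJ* if it satisfies the K- and L-theoretic Farrell–Jones conjectures with coefficients in additive categories and finite wreath products. This class is closed under subgroups and finite products. It contains the hyperbolic, CAT(0) and virtually solvable groups (see [Lü]), and it contains $GL_N(\mathbb Q)$ by a theorem of Rüping [Rü].

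**Theorem B.** *If all vertex groups in a diagram of groupoids $\mathcal G$ are FJ, then $\alpha_{\mathcal G}$ is rationally split injective. If they are also torsion-free, it is an equivalence. The same holds for $\alpha_{\mathcal D}$ under the same hypotheses on the automorphism groups of $\mathcal D$.*

Theorem A comes from a finer statement. Label each vertex of the triangulation of $Y$ by the index $i$ of the set $S_i$ containing it. This defines a simplicial map $p=(t_0,\dots,t_n):Y\to\Delta^n$. For nonempty $I\subset\{0,\dots,n\}$ put
$$U_I=\{t_i>0\text{ for all }i\in I\}.$$
These spaces model the strata and their iterated homotopy links [DW]. Let $\Pi_1$ denote the fundamental groupoid, and define
$$c:\ Y\simeq\operatorname{hocolim}_IU_I\longrightarrow\mathfrak BY:=\operatorname{hocolim}_IB\Pi_1U_I.$$

**Theorem C.** *For $f$ and $G$ as in Theorem A, $\alpha_{\Pi_1U}(c_*\delta(f,G))=0$.*

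In the following corollaries, $f:X\to Y$ is any stratified homotopy equivalence of oriented Witt spaces with $f_*[X]=[Y]$.

**Corollary 1.** *If the fundamental groups of the strata of $Y$ are FJ, then $f_*\mathcal L(X)$ and $\mathcal L(Y)$ have the same image in $H_*(B\Pi(Y);\mathbb Q)$. If the fundamental groups of all components of all $U_I$ are FJ, they have the same image in $H_*(\mathfrak BY;\mathbb Q)$.*

The remaining corollaries have no hypothesis on groups.

**Corollary 2.** *Let $q\ge1$, and let $a\in H^q(Y;\mathbb Q)=\operatorname{Ext}^q(\mathbb Q_Y,\mathbb Q_Y)$ be the class of an exact sequence of constructible sheaves*
$$0\to\mathbb Q_Y\to E_1\to\dots\to E_q\to\mathbb Q_Y\to0.$$
*Then $\langle a,f_*\mathcal L(X)\rangle=\langle a,\mathcal L(Y)\rangle$.*

**Corollary 3.** *Every compact complex algebraic variety $Y$ of pure dimension has closed subvarieties $Z_1,\dots,Z_s$ with the following property. For every algebraic Whitney stratification of $Y$ in which each $Z_j$ is a union of strata, and for every $f:X\to Y$ as above,*
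$$f_*\mathcal L(X)=\mathcal L(Y)\in H_*(Y;\mathbb Q).$$

**Corollary 4.** *If $Y$ is a complete toric variety, possibly singular, stratified by its orbits, then $f_*[IC_X]=[IC_Y]$ in $H_n(Y;\mathbf L(\mathbb Q))$, integrally. In particular $f_*\mathcal L(X)=\mathcal L(Y)$.*

Neither $X$ nor $f$ is assumed algebraic. Complete toric varieties are simply connected, so for them (1) gives only the signature. Some condition on the stratification is necessary in Corollary 3: for $d\ge3$ there are manifolds homotopy equivalent to $\mathbb{CP}^d$ with different rational Pontryagin classes [Wa, §14C].

**Credit and scope.** The principle that the fundamental groups of strata and links govern stratified classification and rigidity comes from stratified surgery; see Weinberger [We]. I am not aware of an earlier statement of Theorem A or of the corollaries. Section 3 adapts the constructions of Ranicki [Ra] and Lurie [Lu] to varying groupoids. We do not prove the classical Novikov conjecture for any new group, and we do not claim to have found all stratified homotopy invariants.

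Limits, colimits and Kan extensions of complexes and spectra are derived throughout.

## 2. Proof of Theorem B

We use two standard consequences of the FJ property for a group $\Gamma$; see [LR, §§1–2].

* The Davis–Lück assembly map [DL] for the family of finite subgroups, with target $\mathbf L(k\Gamma)$, is an equivalence after inverting 2. The change of decoration and the passage from virtually cyclic to finite subgroups affect only 2-primary torsion.
* If $\Gamma$ is torsion-free, then $B\Gamma_+\wedge\mathbf L(k)\to\mathbf L(k\Gamma)$ is an equivalence. Here the negative K-groups of $k\Gamma$ vanish, so the projective decoration agrees with $\langle-\infty\rangle$.

The second fact gives the torsion-free assertion. For the other assertion we need a rational retraction of assembly that is natural for *all* functors of groupoids, including non-faithful ones.

The functor $\mathcal H\mapsto\mathbf L(k\mathcal H)$ preserves equivalences, so it is defined on the ∞-category of 1-types. Let $\mathcal F(\mathcal H)$ be the ∞-category of maps $BH\to B\mathcal H$ with $H$ a finite group. Its full subcategory on the objects with $H=1$ is $B\mathcal H$. Hence assembly factors naturally as
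$$B\mathcal H_+\wedge\mathbf L(k)\xrightarrow{\ \iota\ }\operatorname{colim}_{\mathcal F(\mathcal H)}\mathbf L(kH)\xrightarrow{\ \beta\ }\mathbf L(k\mathcal H).$$
The augmentations $kH\to k$ give a natural map $\varepsilon$ from the middle term to $B\mathcal F(\mathcal H)_+\wedge\mathbf L(k)$.

All terms split as sums over the components of $\mathcal H$, so suppose $\mathcal H=\Gamma$ is a group. Passing to the image of $H$ is left adjoint to the inclusion of the subcategory of $\pi_1$-injective maps. This subcategory is therefore cofinal. It is the orbit category of $\Gamma$ for the family of finite subgroups.

So $\beta$ is the Davis–Lück map, and it is a rational equivalence if $\Gamma$ is FJ. Also $B\mathcal F(\Gamma)\simeq\underline E\Gamma/\Gamma$, and $\varepsilon\iota$ is induced by $B\Gamma\to\underline E\Gamma/\Gamma$. This is a rational homology equivalence because the stabilizers are finite.

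Thus $(\varepsilon\iota)^{-1}\varepsilon\beta^{-1}$ is a rational retraction of assembly, natural on the full subcategory of groupoids with FJ vertex groups. Taking homotopy colimits gives a rational retraction of $\alpha_{\mathcal G}$.

Finally, the automorphism group of a chain $d_0\to\dots\to d_q$ is a subgroup of $\prod_j\operatorname{Aut}(d_j)$. This gives the statement for $\alpha_{\mathcal D}$. ∎

## 3. L-theory of a complex of groupoids

We now realize the target of assembly as the L-theory of a single category. We use Poincaré ∞-categories and two facts from [CDH]: $\mathbf L$ takes Poincaré–Verdier sequences to fibre sequences, and it vanishes on metabolic categories. When 2 is invertible, a Verdier sequence of duality-preserving functors is Poincaré–Verdier.

For a small category $\mathcal C$, let $\operatorname{Mod}(\mathcal C)$ be the ∞-category of functors from $\mathcal C$ to the derived category of $k$. Its compact objects $\operatorname{Perf}(\mathcal C)$ form the thick subcategory generated by the representables $P_x=k[\mathcal C(x,-)]$. Put
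$$\langle A,B\rangle_{\mathcal C}=\operatorname{colim}_{\mathcal C}(A\otimes_kB).$$
A *form of degree $m$* is an object $A$ with a flip-invariant class $\varphi\in H_m\langle A,A\rangle$. In characteristic zero this is the same as an element of $\pi_m\langle A,A\rangle^{hC_2}$.

Computed by the bar construction, $\langle A,A\rangle$ with its flip is strictly functorial in the pair $(\mathcal C,A)$. Here a morphism of pairs is a functor $u$ together with a map $A\to u^*A'$. So left Kan extension $u_!$ pushes forms forward, and
$$\mathcal C\longmapsto\big(\operatorname{Perf}(\mathcal C)^{op},\ A\mapsto\langle A,A\rangle^{hC_2}\big)\tag{2}$$
is a functor to hermitian ∞-categories.

A *complex of groupoids* $(K,\mathcal G)$ is a finite simplicial complex $K$ with a functor $\sigma\mapsto\mathcal G_\sigma$ to possibly empty groupoids. A morphism is a simplicial map $u$ with a natural transformation $\mathcal G\to\mathcal G'\circ u$. Let $\mathcal C=\int\mathcal G$ be the Grothendieck construction, with objects $(\sigma,x)$ for $x\in\mathcal G_\sigma$. By Thomason's theorem $B\mathcal C\simeq\operatorname{hocolim}B\mathcal G_\sigma$.

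Write $\bar\sigma$ for the complex of faces of $\sigma$. Recall that the colimit over $K$ of a diagram $E$ of complexes or spectra has a cellular filtration, with one subquotient $E(\sigma)[\dim\sigma]$ for each simplex.

**Lemma 3.1.** *For complexes of groupoids, (2) is a Poincaré ∞-category, and morphisms induce duality-preserving functors.*

*Proof.* Take the colimit first along the fibres of $\mathcal C\to K$. For every $B\in\operatorname{Mod}(\mathcal C)$ this gives
$$\langle P_{(\sigma,x)},B\rangle\simeq\operatorname{colim}_{\tau\in\bar\sigma}B(\tau,x_\tau),\tag{3}$$
where $x_\tau$ is the image of $x$ in $\mathcal G_\tau$. The right side is a finite colimit of evaluation functors, so it is corepresented by a compact object. Hence every compact $A$ has a compact dual $DA$ with $\langle A,B\rangle\simeq\hom(DA,B)$.

For a morphism $u$, the natural map $\langle A,u^*B\rangle\to\langle u_!A,B\rangle$ is an equivalence. It suffices to check this for representable $A$. By (3) it then follows from the cofinality of $\bar\sigma\to\overline{u\sigma}$, which holds because the preimage of each face of $u\sigma$ is a face of $\sigma$. By Yoneda, the comparison map $Du_!A\to u_!DA$ is an equivalence.

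It remains to prove biduality for representables. The object $P_{(\sigma,x)}$ is the pushforward of the constant functor $k$ on $\bar\sigma$ with trivial groupoids. So it suffices to treat that functor.

Let $d=\dim\sigma$. By the cellular filtration, $(Dk)(\rho)$ is the cochain complex spanned by the faces containing $\rho$. It is acyclic unless $\rho=\sigma$. Thus $Dk$ is $k[-d]$, supported at $\sigma$. It follows that $\langle Dk,B\rangle\simeq B(\sigma)$, so $D^2k\simeq P_\sigma=k$. The biduality map is the transpose of the universal element of $H_0\langle k,Dk\rangle$, so it is nonzero. Since $\operatorname{End}(k)=k$, it is an equivalence. ∎

Write $\mathbf L(K,\mathcal G)$ for the resulting L-spectrum. Over a point it is $\mathbf L(k\mathcal G)$.

**Proposition 3.2.** *There is an equivalence*
$$\operatorname{colim}_{\sigma\in K}\mathbf L(k\mathcal G_\sigma)\simeq\mathbf L(K,\mathcal G),$$
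*natural in $(K,\mathcal G)$.*

*Proof.* **Localization.** Let $K'\subset K$ be a subcomplex. Let $i:\mathcal C'\to\mathcal C$ and $j:\mathcal C''\to\mathcal C$ be the full subcategories over $K'$ and $K-K'$. No arrow leaves $\mathcal C'$, so $i_!$ and $j_*$ are extension by zero. The functor $j^*$ preserves compact objects, and it has the fully faithful left adjoint $j_!$. Therefore
$$\operatorname{Perf}(\mathcal C')\xrightarrow{i_!}\operatorname{Perf}(\mathcal C)\xrightarrow{j^*}\operatorname{Perf}(\mathcal C'')$$
is a Verdier sequence. Give the last term the pairing $\langle j_*-,j_*-\rangle_{\mathcal C}$. Then
$$\hom(j^*DA,B)\simeq\langle A,j_*B\rangle\simeq\langle j_*j^*A,j_*B\rangle.$$
So $j^*$ preserves duality, and the sequence is Poincaré–Verdier.

If $K-K'$ is a single $d$-simplex $\sigma$, the quotient pairing is $\langle-,-\rangle_{\mathcal G_\sigma}[d]$. We obtain a fibre sequence
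$$\mathbf L(K',\mathcal G)\to\mathbf L(K,\mathcal G)\to\Sigma^d\mathbf L(k\mathcal G_\sigma).\tag{4}$$

**Constant diagrams on a simplex.** Suppose that $\mathcal G$ is constant with value $\mathcal H$, and that $K-K'=\{\sigma,\tau\}$ is an elementary collapse. The quotient category consists of arrows $A_\sigma\to A_\tau$ in $\operatorname{Perf}(\mathcal H)$. Its pairing is a shift of the cofibre of $\langle A_\sigma,B_\sigma\rangle\to\langle A_\tau,B_\tau\rangle$. This is a metabolic category, so the collapse does not change $\mathbf L$. A simplex collapses to a vertex, and hence
$$\mathbf L(\bar\sigma,\mathcal H)\xrightarrow{\ \simeq\ }\mathbf L(k\mathcal H).\tag{5}$$

**The comparison map.** Let $T$ be the poset of pairs $\tau\le\sigma$ of simplices of $K$, with an arrow $(\tau,\sigma)\to(\tau',\sigma')$ when $\tau\le\tau'\le\sigma'\le\sigma$. The constant diagram $(\bar\tau,\mathcal G_\sigma)$ maps both to $(\mathrm{pt},\mathcal G_\sigma)$ and to $(K,\mathcal G)$. This gives natural maps
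$$\operatorname{colim}_K\mathbf L(k\mathcal G_\sigma)\longleftarrow\operatorname{colim}_T\mathbf L(\bar\tau,\mathcal G_\sigma)\longrightarrow\mathbf L(K,\mathcal G).$$
The projection $T\to K$, $(\tau,\sigma)\mapsto\sigma$, is cofinal, because the nerve of its comma category under $\rho$ is a subdivision of $\bar\rho$. By (5) the left map is an equivalence. We obtain a natural map $\theta$ from the left term to the right term.

By (5), $\theta$ is an equivalence for a constant diagram on a simplex. Now let $\sigma$ be a maximal simplex of $K$ and put $K'=K-\{\sigma\}$. Both the source and the target of $\theta$ send
$$\begin{array}{ccc}(\partial\sigma,\mathcal G_\sigma)&\to&(K',\mathcal G)\\ \downarrow&&\downarrow\\ (\bar\sigma,\mathcal G_\sigma)&\to&(K,\mathcal G)\end{array}$$
to a pushout. Indeed, the map of vertical cofibres is the identity of $\Sigma^d\mathbf L(k\mathcal G_\sigma)$, by the cellular filtration and by (4) respectively. Induction on the number of simplices finishes the proof. ∎

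With trivial groupoids, the proposition gives $\mathbf L(K)\simeq|K|_+\wedge\mathbf L(k)$. In general it identifies the target of $\alpha_{\mathcal G}$ with $\mathbf L(K,\mathcal G)$, compatibly with morphisms.

## 4. Self-dual complexes

### 4.1 The L-homology class

Let $(F,\lambda)$ be self-dual on $X=|K|$. Define a functor on $K$ by
$$A_F(\sigma)=R\Gamma(\operatorname{st}\sigma,F)^*,$$
where $\operatorname{st}\sigma$ is the open star. Sections over $\operatorname{st}\sigma$ compute the stalk at an interior point of $\sigma$. The functor $E\mapsto A_E$ is a tensor anti-equivalence from complexes constructible for the triangulation to $\operatorname{Perf}(K)$ [KS, §8.1]. Moreover $\langle A_F,A_E\rangle=R\Gamma(X,F\otimes E)^*$.

So $D$ corresponds to Verdier duality, and $(A_F,\lambda)$ is a Poincaré form. Its class is
$$[F]\in\pi_m\mathbf L(K)=H_m(X;\mathbf L(k)).$$

The signature identifies $H_m(X;\mathbf L(k))\otimes\mathbb Q$ with $\bigoplus_jH_{m-4j}(X;\mathbb Q)$. It is known that $[F]$ then becomes the L-class of [CS]; see [CSW] and [Wo, §§4–5]. We recall the reason, ignoring signs that depend only on degrees and affect none of our statements.

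The pullback of $F$ to a triangulated cylinder is a cobordism, so $[F]$ is invariant under subdivision. Let $g:X\to\partial\Delta^{d+1}$ be simplicial. By (4), the reduced part of $g_*[F]$ is obtained by evaluating $g_!A_F$ at a top simplex. It is therefore the Witt class of the cohomology of $F$ on a generic fibre of $g$. The signatures of these fibres are what defines the L-class, after crossing $X$ with a sphere $S^\ell$ if necessary. Crossing with $S^\ell$ suspends $[F]$, by induction on $\ell$, because the pullback of $F$ to $X\times D^\ell$ is a Poincaré pair bounding its pullback to $X\times S^{\ell-1}$.

### 4.2 Pullback

In the next lemma the spaces may also be open subsets of stratified polyhedra, or covering spaces of such subsets.

**Lemma 4.1.** *A stratified homotopy equivalence $h:U\to V$ induces an equivalence $h^*$ of constructible derived categories. In particular, $R\Gamma(V,E)\simeq R\Gamma(U,h^*E)$ for constructible $E$.*

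*Proof.* Let $H$ be a stratified homotopy. The cohomology sheaves of $H^*E$ are constant on each segment $\{x\}\times[0,1]$. By [KS, Prop. 2.7.8], $H^*E$ is the pullback of its direct image under the projection that collapses these segments. Thus $H_0^*E\cong H_1^*E$, naturally in $E$. So a homotopy inverse of $h$ induces an inverse of $h^*$. The last assertion follows from $H^q(V;E)=\operatorname{Hom}(k_V,E[q])$. ∎

Let $f:X\to Y$ be a stratified homotopy equivalence and $(G,\lambda)$ a self-dual complex on $Y$. We give $f^*G$ the functional $\lambda\circ(f^*)^{-1}$.

**Lemma 4.2.** *The complex $f^*G$ is self-dual.*

*Proof.* Verdier duality preserves constructibility [Bo, V.8]. By Yoneda, self-duality of $G$ therefore means that $\lambda$ induces bijections
$$\operatorname{Hom}(E,G)\to H^m(Y;G\otimes E)^*$$
for all constructible $E$. By Lemma 4.1 this condition is preserved by $f^*$. ∎

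We normalize $IC_X$ to be $k$ in degree zero on the regular part $S_n$.

**Lemma 4.3.** *If $X$ and $Y$ are oriented Witt spaces and $f_*[X]=[Y]$, then $f^*IC_Y\cong IC_X$ as self-dual complexes of degree $n$.*

*Proof.* The map $f$ restricts to stratified homotopy equivalences $X-X_i\to Y-Y_i$. For the open inclusions $j$ between these sets, $Rj_*$ preserves constructibility [Bo, V.3]. It is therefore right adjoint to $j^*$ on the constructible categories, and so it commutes with the equivalences $f^*$. Truncation also commutes with $f^*$. Deligne's construction [GM] now gives $f^*IC_Y\cong IC_X$, extending the identity on the regular part.

A map $IC_X\to\mathbb DIC_X[-n]\cong IC_X$ is determined by its restriction to the regular part [Bo, V.9]. Hence a functional on $H^n(X;IC_X\otimes IC_X)$ is determined by the class in $H_n(X;k)$ obtained by composing it with the unit $k_X\to IC_X\otimes IC_X$. The intersection pairing gives the class $[X]$. The functional transported from $Y$ gives $f_*^{-1}[Y]=[X]$. So the two agree. ∎

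## 5. Neighbourhoods of strata

A stratified map need not respect the open sets $U_I$. We now shrink these sets so that it does, without changing their stratified homotopy types.

By fullness, $S_i=\{t_i>0,\ t_j=0\text{ for }j>i\}$. A *tube system* in $X$ is a family of open sets $S_i\subset N_i\subset U_{\{i\}}$ such that, for every nonempty $I$, the inclusion
$$N_I:=\bigcap_{i\in I}N_i\ \subset\ U_I$$
is a stratified homotopy equivalence. A tube system covers $X$, and $U$ itself is one.

**Lemma 5.1.** *Given open sets $W_i\supset S_i$, there is a tube system with $N_i\subset W_i$.*

*Proof.* Let $\Delta_i=\{t\in\Delta^n:t_i>0,\ t_j=0\text{ for }j>i\}$. Since $p$ is a closed map, $V_i=\Delta^n-p(X-W_i)$ is an open neighbourhood of $\Delta_i$. It satisfies $p^{-1}V_i\subset W_i$.

On $\{t_i>0\}\subset\Delta^n$ use the coordinates
$$\pi_i(t)=\frac{(t_0,\dots,t_i,0,\dots,0)}{t_0+\dots+t_i},\qquad u_j=\frac{t_j}{t_0+\dots+t_j}\quad(j>i).$$
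They identify this set with $\Delta_i\times[0,1)^{n-i}$. Using the distance to the complement of $V_i$, choose a continuous function $\epsilon_i:\Delta_i\to(0,1]$ such that
$$N_i'=\{t_i>0,\ u_j<\epsilon_i(\pi_i(t))\text{ for all }j>i\}\subset V_i.$$
Put $N_i=p^{-1}N_i'$.

Fix $I$ and let $a=\min I$. On $Z_a=\{t\in\Delta^n:t_i>0\text{ for all }i\in I\}$ use the coordinates $(\pi_a,u_{a+1},\dots,u_n)$. For $j>a$ put
$$\eta_j=\min_{i\in I,\ i<j}\epsilon_i\circ\pi_i.$$
This continuous positive function depends only on $\pi_a,u_{a+1},\dots,u_{j-1}$. Define
$$Z_l=\{t\in Z_a:u_j<\eta_j\text{ for }a<j\le l\},$$
so that $Z_n=\bigcap_{i\in I}N_i'$.

Consider the homotopy $h_s$ that replaces $u_l$ by $(1-s+s\eta_l)u_l$ and fixes the other coordinates. It preserves both $Z_{l-1}$ and $Z_l$, and $h_1(Z_{l-1})\subset Z_l$. So $Z_l\subset Z_{l-1}$ is a homotopy equivalence. Moreover, $h_s$ does not change which $t_j$ vanish.

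Write a point of $X$ as $\sum t_jx_j$, where $x_j$ lies in the face of its carrier spanned by the vertices labelled $j$. Then $h_s$ lifts to
$$\sum t_jx_j\longmapsto\sum h_s(t)_j\,x_j.$$
The lift is continuous because $h_s(t)_j$ is continuous and vanishes where $t_j$ does. It keeps every point in its open simplex, so it is stratified. Thus each inclusion $p^{-1}Z_l\subset p^{-1}Z_{l-1}$ is a stratified homotopy equivalence. Their composite is $N_I\subset U_I$. ∎

**Lemma 5.2.** *Let $f:X\to Y$ be a stratified homotopy equivalence. Let $N$ and $M$ be tube systems in $X$ and $Y$ with $f(N_i)\subset M_i$. Then each $f:N_I\to M_I$ is a stratified homotopy equivalence.*

*Proof.* Choose a stratified homotopy inverse $g$ and stratified homotopies $fg\simeq\mathrm{id}$ and $gf\simeq\mathrm{id}$. The points whose whole track under the first homotopy lies in $M_i$ form an open neighbourhood of $S_i$. By Lemma 5.1 there is a tube system $M'\subset M$ such that $g(M_i')\subset N_i$ and the tracks of $M_i'$ lie in $M_i$. Likewise there is a tube system $N'\subset N$ such that $f(N_i')\subset M_i'$ and the tracks of $N_i'$ under the second homotopy lie in $N_i$.

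In the sequence
$$N_I'\xrightarrow{f}M_I'\xrightarrow{g}N_I\xrightarrow{f}M_I,$$
both two-fold composites are stratified homotopic to inclusions. These inclusions are stratified homotopy equivalences by the definition of a tube system. Hence $g$ has a left and a right inverse in the stratified homotopy category, and all three maps are equivalences. ∎

## 6. Proof of Theorem C

The plan is to construct a form whose class is the assembly of $c_*[F]$, in a way that is natural for stratified homotopy equivalences.

A tube system $N$ gives a complex of groupoids $(\Delta^n,\Pi_1N)$, with value $\Pi_1N_I$ on the face $I$. Let $\mathcal C^N$ be its Grothendieck construction. As in §1.3 we have a map
$$c^N:X\simeq\operatorname{hocolim}_IN_I\to B\mathcal C^N.$$
It is natural for maps that respect the tube systems.

### 6.1 Atlases

Call an open subset of $X$ *basic* if it is the open star of a simplex in some subdivision of $K$. Basic sets are contractible and form a basis of the topology. On a basic set $O$, the sections of any constructible complex compute its stalk at a fixed point of $O$. So $R\Gamma(O,F)$ has finite-dimensional cohomology, and cup product gives
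$$R\Gamma(O,F)\otimes R\Gamma(O,F)\simeq R\Gamma(O,F\otimes F).\tag{6}$$

An *atlas* for $N$ is a poset $\mathcal O$ together with a nonempty index set $I_o$ and a basic set $O_o\subset N_{I_o}$ for each $o\in\mathcal O$, subject to two conditions.

1. An arrow $o\to o'$ implies $I_o\supset I_{o'}$ and $O_o\subset O_{o'}$.
2. For each $I$ and each $y\in N_I$, the poset $\{o:I_o\supset I,\ y\in O_o\}$ is nonempty and cofiltered. Here we include $I=\emptyset$, with $N_\emptyset=X$.

For example, $K$ is an atlas for $U$, with $I_\sigma=p(\sigma)$ and $O_\sigma=\operatorname{st}\sigma$. The carrier of $y$ is an initial object of the poset in condition 2. We call this the *star atlas*.

We use the following form of descent. Let $o\mapsto O_o$ be a diagram of open subsets of a space $Z$ such that $\{o:y\in O_o\}$ is nonempty and cofiltered for every $y\in Z$. Then for every bounded complex $E$,
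$$R\Gamma(Z,E)\simeq\lim_oR\Gamma(O_o,E).\tag{7}$$
Indeed, let $k_{O_o}$ be the constant sheaf on $O_o$ extended by zero. The map $\operatorname{colim}_ok_{O_o}\to k_Z$ is an equivalence on stalks, because cofiltered posets are contractible. Applying $R\operatorname{Hom}(-,E)$ gives (7).

### 6.2 The form of an atlas

Let $(F,\lambda)$ be self-dual and put $A_{\mathcal O}(o)=R\Gamma(O_o,F)^*$. By (6) there is a natural map
$$\langle A_{\mathcal O},A_{\mathcal O}\rangle\longrightarrow R\Gamma(X,F\otimes F)^*.$$
It is an equivalence, because its linear dual is the map (7) for $F\otimes F$. So $\lambda$ defines a form on $A_{\mathcal O}$.

Choose points $x_o\in O_o$. Define a functor $q:\mathcal O\to\mathcal C^N$ by $q(o)=(I_o,x_o)$. On an arrow $o\to o'$ it uses the unique homotopy class of paths from $x_o$ to $x_{o'}$ in $O_{o'}$. Put
$$\Sigma(\mathcal O,F)=q_!(A_{\mathcal O},\lambda).$$

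For the star atlas this form is Poincaré, and its class is
$$[\Sigma(K,F)]=\alpha_{\Pi_1U}(c_*[F]).\tag{8}$$
To see this, apply Proposition 3.2 and the naturality of assembly to the morphisms
$$(K,\text{trivial})\longleftarrow(K,\sigma\mapsto\Pi_1\operatorname{st}\sigma)\longrightarrow(\Delta^n,\Pi_1U).$$
The first is an equivalence, and $q$ is its inverse followed by the second.

For any atlas we can compute the values of $q_!A_{\mathcal O}$. Let $x\in N_I$, and let $\widetilde N_{I,x}$ be the universal cover of the component of $N_I$ containing $x$, based at $x$. The comma category of $q$ over $(I,x)$ is the poset of pairs consisting of an element $o$ with $I_o\supset I$ and a lift of $O_o$ to $\widetilde N_{I,x}$. The pairs whose lift contains a given point form one of the posets in condition 2. The pointwise formula for Kan extension and (7) therefore give
$$\big((q_!A_{\mathcal O})(I,x)\big)^*\simeq R\Gamma(\widetilde N_{I,x},F).\tag{9}$$

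**Lemma 6.1.** *Let $h:X\to X'$ be a stratified homotopy equivalence. Let $N$ and $N'$ be tube systems with $h(N_i)\subset N_i'$, and let $\mathcal O$ and $\mathcal O'$ be atlases for them. Suppose that a functor $u:\mathcal O\to\mathcal O'$ satisfies $I_{u(o)}=I_o$ and $h(O_o)\subset O_{u(o)}$. Then $h:\mathcal C^N\to\mathcal C^{N'}$ is an equivalence, and for every self-dual $F'$ on $X'$ there is an equivalence of forms*
$$h_!\Sigma(\mathcal O,h^*F')\simeq\Sigma(\mathcal O',F').$$

*Proof.* The first assertion follows from Lemma 5.2.

The dual of pullback of sections is a map $A_{\mathcal O}\to u^*A_{\mathcal O'}$. Pullback commutes with cup products, and by definition $h^*$ identifies the two functionals. So the adjoint map $u_!A_{\mathcal O}\to A_{\mathcal O'}$ preserves the forms. Paths in the contractible sets $O_{u(o)}$ give a natural isomorphism $hq\cong q'u$. We obtain a form-preserving map
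$$h_!q_!A_{\mathcal O}\simeq q'_!u_!A_{\mathcal O}\longrightarrow q'_!A_{\mathcal O'}.$$

It suffices to show that this map is an equivalence at each object $(I,h(x))$. By (9), its linear dual there is the pullback
$$R\Gamma(\widetilde N'_{I,h(x)},F')\longrightarrow R\Gamma(\widetilde N_{I,x},h^*F').$$
By Lemma 5.2, $h:N_I\to N_I'$ is a stratified homotopy equivalence. Lifting the homotopies shows that the induced map of universal covers is one too. Lemma 4.1 completes the proof. ∎

### 6.3 A common atlas

Let $f$ and $G$ be as in Theorem C, and put $F=f^*G$. Let $K_X,K_Y$ be the triangulations and $U^X,U^Y$ the standard tube systems. By Lemma 5.1, choose a tube system $N$ in $X$ with $f(N_i)\subset U^Y_{\{i\}}$.

Let $\mathcal O$ be the set of triples $o=(\sigma,\tau,O)$, where $\sigma\in K_X$ and $\tau\in K_Y$ have the same set of labels $I_o$, and $O$ is a basic set with
$$O\subset N_{I_o}\cap\operatorname{st}\sigma\cap f^{-1}(\operatorname{st}\tau).$$
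There is an arrow $(\sigma,\tau,O)\to(\sigma',\tau',O')$ when $\sigma'\le\sigma$, $\tau'\le\tau$ and $O\subset O'$.

We check that $\mathcal O$ is an atlas for $N$. Condition 1 is clear. Given $y\in X$, let $J=\{i:y\in N_i\}$, which is nonempty. Let $\sigma_y$ and $\tau_y$ be the faces of the carriers of $y$ and $f(y)$ spanned by the vertices with labels in $J$. Both have label set exactly $J$, since $N_J\subset U^X_J$ and $f(N_J)\subset U^Y_J$. So $(\sigma_y,\tau_y,O)$ lies in $\mathcal O$ for all sufficiently small basic $O\ni y$.

Any triple $(\sigma,\tau,O')$ with $y\in O'$ has its labels in $J$, and hence satisfies $\sigma\le\sigma_y$ and $\tau\le\tau_y$. It therefore receives an arrow from $(\sigma_y,\tau_y,O)$ once $O$ is small enough. This proves condition 2.

Now apply Lemma 6.1 to $h=\mathrm{id}_X$ and $u(o)=\sigma$. Together with (8), it shows that $\Sigma(\mathcal O,F)$ is Poincaré, with class $\alpha_{\Pi_1N}(c^N_*[F])$. Apply the lemma again to $h=f$ and $u(o)=\tau$. It shows that the morphism $(\Delta^n,\Pi_1N)\to(\Delta^n,\Pi_1U^Y)$ sends this class to $\alpha_{\Pi_1U^Y}(c_*[G])$. By the naturality of assembly and of $c^N$,
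$$\alpha_{\Pi_1U^Y}(c_*f_*[F])=\alpha_{\Pi_1U^Y}(c_*[G]).$$
This is Theorem C. ∎

## 7. Proofs of Theorem A and the corollaries

In this section $K=K_Y$ and $U=U^Y$.

**Proof of Theorem A.** Sending a chain $d_0\to\dots\to d_q$ to $d_0$ defines a functor $\int\mathcal D_\bullet\to\mathcal D$. Its comma category under an object $e$ is contractible: prefixing $e$ to a chain gives natural arrows $d_\bullet\leftarrow(e,d_\bullet)\to(e)$. By Quillen's Theorem A, this functor gives the equivalence $\operatorname{hocolim}_q B\mathcal D_q\simeq B\mathcal D$ used in §1.2.

Let $K_I=\{\sigma\in K:p(\sigma)\supset I\}$, and let $\mathcal G_I$ be the groupoid obtained by inverting all its arrows. The nerve of $K_I$, as a subcomplex of the barycentric subdivision, is a deformation retract of $U_I$. Taking barycentres therefore gives equivalences $\mathcal G_I\to\Pi_1U_I$, natural in $I$. Under them, $c$ is induced by the functor $K\to\int\mathcal G$, $\sigma\mapsto(p(\sigma),\sigma)$.

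Write $\sigma_{\le i}$ for the face of $\sigma$ spanned by the vertices with label at most $i$. For $I=\{i_0>\dots>i_q\}$, send $\sigma\in K_I$ to the chain
$$r(\sigma_{\le i_0})\to r(\sigma_{\le i_1})\to\dots\to r(\sigma_{\le i_q}).$$
If $\sigma\to\tau$ is an arrow of $K_I$ and $i\in I$, then the open simplices $\sigma_{\le i}$ and $\tau_{\le i}$ both lie in $S_i$. So $r$ inverts the arrow between them. We obtain functors $\mathcal G_I\to\mathcal D_q$ that commute with deleting indices. They form a map of diagrams of groupoids, and so they commute with assembly.

The composite
$$K\to\textstyle\int\mathcal G\to\int\mathcal D_\bullet\to\mathcal D$$
is exactly the functor induced by $r$. Hence $\alpha_{\mathcal D}(r_*\delta(f,G))$ is the image of $\alpha_{\mathcal G}(c_*\delta(f,G))$, which vanishes by Theorem C. ∎

In the remaining proofs we take $k=\mathbb Q$ and $G=IC_Y$, and we use Lemma 4.3.

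**Proof of Corollary 1.** The stratum index never increases along an arrow of $\Pi(Y)$. So a word representing an endomorphism stays in one stratum, as do all relations between such words. The nerve of the poset of open simplices in a stratum is homotopy equivalent to that stratum. Thus the automorphism groups of $\Pi(Y)$ are the fundamental groups of the strata. Apply Theorems A and B with $r=\mathrm{id}$. The second assertion follows from Theorems B and C. ∎

**Proof of Corollary 2.** Let $\mathcal E$ be a small model of the category of exact sequences
$$0\to\mathbb Q\to V_1\to\dots\to V_q\to\mathbb Q\to0$$
of finite-dimensional rational vector spaces. Its morphisms are the chain maps that are the identity at both ends. Each automorphism group of $\mathcal E$ embeds in some $GL_N(\mathbb Q)$, so it is FJ by [Rü].

The rule $\sigma\mapsto\Gamma(\operatorname{st}\sigma,E_\bullet)$ takes stalks of the given sequence. It inverts arrows within a stratum, because each $E_j$ is locally constant there. It therefore defines a functor $r:\Pi(Y)\to\mathcal E^{op}$.

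The tautological exact sequence of functors on $\mathcal E$ has a class
$$b\in\operatorname{Ext}^q_{\operatorname{Fun}(\mathcal E,\mathrm{Vect})}(\mathbb Q,\mathbb Q)=H^q(B\mathcal E^{op};\mathbb Q).$$
The pullback of this sequence to $K^{op}$ is the given sequence of sheaves, so $r^*b=a$. Apply Theorems A and B and evaluate $b$. ∎

**Proof of Corollary 3.** We use Nori's theorem [No, Theorem 3]: on a complex algebraic variety, the Ext groups between algebraically constructible sheaves of rational vector spaces, computed among all sheaves, are the Yoneda Ext groups of the category of algebraically constructible sheaves.

Choose a homogeneous basis of $H^{>0}(Y;\mathbb Q)$. By Nori's theorem, each basis element is the class of an exact sequence as in Corollary 2, with algebraically constructible terms. Only finitely many sheaves occur. Choose closed subvarieties $Z_1,\dots,Z_s$ such that all these sheaves are locally constant on the pieces of the partition that the $Z_j$ generate.

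The sheaves are then constructible for every stratification in the statement. Such a stratification makes $Y$ a Witt space, since all its strata have even codimension. By Corollary 2, every class of positive degree vanishes on $f_*\mathcal L(X)-\mathcal L(Y)$. For degree zero, apply Theorems A and B to the discrete category $\pi_0(Y)$. ∎

**Proof of Corollary 4.** Let $O_1,\dots,O_s$ be the torus-invariant affine charts of $Y$. They are unions of orbits. Each intersection $O_J$ is again such a chart, and it deformation retracts onto its closed orbit, which is a torus [Fu]. So $O_J$ is aspherical with free abelian fundamental group.

Let $\mathcal D=\int_J\Pi_1O_J$, where $J$ runs over the nonempty subsets of $\{1,\dots,s\}$. Then
$$B\mathcal D\simeq\operatorname{hocolim}_JO_J\simeq Y.$$
For $\sigma\in K$, let $J(\sigma)$ index the charts that contain the open simplex $\sigma$. Then $\operatorname{st}\sigma\subset O_{J(\sigma)}$, and $J(\sigma)$ depends only on the orbit containing that open simplex. Sending $\sigma$ to the pair consisting of $J(\sigma)$ and the barycentre of $\sigma$ therefore defines a functor $r:\Pi(Y)\to\mathcal D$.

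The induced map $Y\to B\mathcal D$ is an equivalence, because it comes from the map $\operatorname{hocolim}_\sigma\operatorname{st}\sigma\to\operatorname{hocolim}_JO_J$ over $Y$. The automorphism groups of $\mathcal D$ are free abelian, so $\alpha_{\mathcal D}$ is an equivalence by Theorem B. Theorem A now gives $\delta(f,IC_Y)=0$. ∎
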